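\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{pro}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prob}[theo]{Problem}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Exp}{\operatorname{Exp}}
\newcommand{\dvol}{\operatorname{dvol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title[Total absolute curvature]{Total absolute curvature of immersed submanifolds in a nonpositively curved space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed $n$-manifold immersed in a Cartan-Hadamard manifold $N$ of dimension $m>n\ge1$. We prove that the total absolute curvature of $M$ satisfies the sharp Chern-Lashof inequality if $N$ is pointwise $\frac{m-1}{m+2}$-pinched, is locally conformally flat, has nonpositive curvature operator of the second kind, or has nonpositive cosectional curvature. Equality holds exactly when $M$ bounds a flat convex body of dimension $n+1$. In particular, the total Gauss-Kronecker curvature of a convex hypersurface in $N$ is at least that of a Euclidean sphere. For these spaces and their products, this answers a question of Willmore and Saleemi from 1966 in every dimension and co-dimension.
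\end{abstract}
\maketitle

\section{Introduction}

By a theorem of Fenchel, a closed space curve has total curvature at least $2\pi$. The form that this fact takes in higher dimensions was found by Chern and Lashof \cite{CL} in 1957. Let $M$ be a closed connected $n$-manifold, $n\ge 1$, smoothly immersed in a Riemannian manifold $N$ of dimension $m>n$. Let $\alpha$ be its second fundamental form, and write $A_\xi=-\ip{\xi}{\alpha}$ for a normal vector $\xi$. The \emph{total absolute curvature} of $M$ is the integral over the unit normal bundle
$$
\tau(M)=\frac1{|S^{m-1}|}\int_M\int_{|\xi|=1}|\det A_\xi|\,d\xi\,\dvol .
$$
Chern and Lashof showed that for $N=\R^m$,
\begin{equation}\label{ineq-CL}
\tau(M)\ge 2,
\end{equation}
with equality if and only if $M$ is embedded as a convex hypersurface of an affine $(n+1)$-plane. When $M$ bounds a convex body of $N$, \eqref{ineq-CL} becomes the \emph{total curvature inequality} for the Gauss-Kronecker curvature,
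\begin{equation}\label{ineq-GK}
\int_M GK\,\dvol\ge |S^{m-1}|.
\end{equation}

Several sharp estimates for the mean curvature $H=\frac1n\tr\alpha$ are now known in a Cartan-Hadamard manifold, that is, when $N$ is complete and simply connected with sectional curvature $K\le0$. Heintze \cite{Heintze} bounded $\int_M|H|^2$ from below by the first eigenvalue of $M$, and Niu and Xu \cite{NX} obtained the optimal bound for $K\le\delta<0$. The Willmore-Chen inequality $\int_M|H|^n\ge|S^n|$ for $n\ge3$ follows from the Sobolev inequality in the recent preprint of OpenAI \cite{OAI} on the Cartan-Hadamard conjecture, which Chen and Ma \cite{CM} extended to higher co-dimension. These results concern the trace of $A_\xi$, and give no lower bound for its determinant. On the other hand, \eqref{ineq-GK} implies the Euclidean isoperimetric inequality \cite{Kleiner,GS}. The following question goes back to Willmore and Saleemi \cite{WS}, and was taken up by Gromov \cite[p.~66]{BGS}.

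\smallskip
\textit{Do \eqref{ineq-CL} and \eqref{ineq-GK} remain true in a Cartan-Hadamard manifold?}
\smallskip

The answer is positive for curves \cite{BH,Tsukamoto}. For $m\le3$ the Gauss-Bonnet theorem gives \eqref{ineq-GK}, and the equality case of \eqref{ineq-CL} for surfaces in a $3$-manifold was settled in \cite{GHRS}. For larger $m$, \eqref{ineq-GK} was proved by Ghomi and Stavroulakis \cite{GSt} when $K$ is constant near $M$, and by Ghomi \cite{Gnull} when the nullity of $N$ is at least $m-3$. For pinched negative curvature, Ghomi \cite{Gpinch} proved \eqref{ineq-GK} for hypersurfaces of small diameter. He removed the restriction on the diameter for $m=4$ and $m=5$, with pinching constants $1/\sqrt3\approx0.58$ and $(1+\sqrt{113})/14\approx0.83$.

Our main result answers the question under pointwise conditions on the curvature of $N$, with no restriction on the dimension, co-dimension, size or shape of $M$. Two of the conditions need to be recalled. We write the curvature tensor so that $R_{ijij}=K(e_i\wedge e_j)$ in an orthonormal basis, and for a symmetric $2$-tensor $h$ we put
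$$
\mathring R(h)=-\sum R_{ijkl}h_{ik}h_{jl}.
$$
The \emph{curvature operator of the second kind} (see \cite{BK}) is nonpositive if $\mathring R(h)\le0$ for all traceless $h$. The \emph{cosectional curvature}, introduced by Petrunin \cite{Petrunin} in the study of polyhedral approximations, is nonpositive if $R=-\sum_i\sigma_i\otimes\sigma_i$ for finitely many decomposable $2$-forms $\sigma_i$.

\begin{theo}\label{thm-main}
Let $N$ be a Cartan-Hadamard manifold of dimension $m\ge2$. Assume that at each point of $N$ one of the following holds:
\begin{enumerate}[\rm(i)]
\item $K\le\delta$ and $\Ric\ge(m+2)\delta$ for some $\delta\le0$, which may depend on the point;
\item the Weyl tensor vanishes;
\item the curvature operator of the second kind is nonpositive;
\item the cosectional curvature is nonpositive.
\end{enumerate}
Then \eqref{ineq-CL} holds for every closed connected immersed submanifold $M$ of dimension $1\le n<m$. In particular, \eqref{ineq-GK} holds for every smooth convex hypersurface.

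Equality holds in \eqref{ineq-CL} if and only if $M$ is embedded as the relative boundary of a convex subset of $N$ that is isometric to a convex body of $\R^{n+1}$.

The same is true if $N$ is a Riemannian product of such manifolds and a Euclidean space.
\end{theo}

Condition (i) holds whenever $\frac{m+2}{m-1}\delta\le K\le\delta$. The pinching constant is thus $\frac12$ for $m=4$ and $\frac47$ for $m=5$, and the pinching need only be pointwise. For $m\ge6$ we have found no pinching theorem in the literature that is free of a bound on the diameter. The universal covers of sufficiently pinched Gromov-Thurston manifolds \cite{GT} satisfy (i), and complex hyperbolic space is a borderline case of it. Conditions (ii)--(iv) involve no lower curvature bound. Condition (iv) is automatic when the nullity is at least $m-3$, so Theorem \ref{thm-main} contains the total curvature inequality of \cite{Gnull} and the rigidity theorem of \cite{GHRS}.

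All four cases come from one algebraic criterion. For a curvature tensor $R$ and a symmetric bilinear form $A$ on a Euclidean space of dimension $m$, consider the \emph{Gauss-Bonnet polynomial}
\begin{equation}\label{def-P}
P_R(A)=\sum_{0\le 2j\le m}\frac{\delta^{i_1\cdots i_m}_{l_1\cdots l_m}}{4^j\,j!\,(m-2j)!}\prod_{a=1}^{j}R_{i_{2a-1}i_{2a}l_{2a-1}l_{2a}}\prod_{b=2j+1}^mA_{i_bl_b},
\end{equation}
where repeated indices are summed. Its part of top degree is $\det A$, and $P_R(A)=\det A+K$ when $m=2$. We call a polynomial $P(A)$ \emph{real-rooted} if $s\mapsto P(A+sI)$ has only real zeros for every $A$.

\begin{theo}\label{thm-criterion}
The conclusions of Theorem \ref{thm-main} hold in every Cartan-Hadamard manifold whose Gauss-Bonnet polynomial is real-rooted at each point.
\end{theo}

In \cite{Gnull,Gpinch} the Chern-Gauss-Bonnet formula is applied to the convex body itself. Its term linear in $R$ has the right sign, but the higher terms have to vanish or be small. We apply the formula, in the Gaussian version of Mathai and Quillen \cite{MQ}, to the gradient of an auxiliary convex function $u$. This function solves an obstacle problem for the equation $P_R(\nabla^2u)=0$, with $M$ as the obstacle. Real-rootedness makes the equation elliptic. The whole Gauss-Bonnet integrand then vanishes away from $M$, and on $M$ it is at most its leading term.

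Some of the ideas come from other subjects. The use of an envelope whose Monge-Amp\`ere mass sits on the contact set is modelled on Alexandrov's maximum principle and on pluripotential theory \cite{BT}. The link between real zeros and ellipticity is due to G\aa rding \cite{Garding} and Caffarelli, Nirenberg and Spruck \cite{CNS}, and integration over the graph of a subdifferential is as in Fu \cite{Fu}. When $R$ and $A$ are diagonal, $P_R$ is a matching polynomial, whose zeros are real by Heilmann and Lieb \cite{HL}; see \cite{LS} for related operators preserving real zeros.

The hypothesis $K\le0$ alone does not make $P_R$ real-rooted (Remark \ref{rem-limit}), and we make no claim about the question in that generality.

\section{Proofs of Theorems \ref{thm-main} and \ref{thm-criterion}}

Let $V$ be a Euclidean space, identified with its dual, and let $\Sym(V)$ be the space of symmetric bilinear forms on $V$, with $\ip AB=\tr AB$. The space $\bigoplus_p\Lambda^pV\otimes\Lambda^pV$ is a commutative algebra under
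$$
(a\otimes b)\cdot(a'\otimes b')=(a\wedge a')\otimes(b\wedge b').
$$
It contains $\Sym(V)$ in degree $1$ and the curvature tensors in degree $2$. If $[\,\cdot\,]$ denotes the coefficient of $\mathrm{vol}\otimes\mathrm{vol}$, then \eqref{def-P} reads
\begin{equation}\label{eq-P-exp}
P_R(A)=[e^{A+R}].
\end{equation}
We say that $R$ is \emph{elementary} if its sectional curvature is nonpositive and there is a nonzero $E\ge0$ in $\Sym(V)$ such that $\mathring R(h)\le0$ whenever $\ip hE=0$.

The proofs rest on two propositions. The first is algebraic.

\begin{pro}[Real zeros]\label{prop-real}
If $R$ is a finite sum of elementary curvature tensors, then $P_R$ is real-rooted.
\end{pro}

To state the second, let $N$ be an oriented Cartan-Hadamard manifold, and write $\log_x=\exp_x^{-1}$. For a convex function $u:N\to\R\cup\{+\infty\}$, the graph of its subdifferential is
$$
\Lambda_u=\{(x,\xi)\in TN:\ u(x)<\infty,\ \ u(y)\ge u(x)+\ip{\xi}{\log_xy}\text{ for all }y\in N\}.
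$$
Fix a positive orthonormal frame $e_1,\dots,e_m$ on $N$ with dual coframe $\theta^1,\dots,\theta^m$. The covariant differential of the tautological vector $\xi=\sum\xi^ie_i$ has components $D\xi^i$, which are $1$-forms on $TN$. Put
$$
\gamma(\xi)=(2\pi)^{-m/2}e^{-|\xi|^2/2},\qquad G=\gamma(\xi)\,D\xi^1\wedge\dots\wedge D\xi^m .
$$
The density $|G|$ can be integrated over any countably $m$-rectifiable subset of $TN$.

\begin{pro}[Lower bound on the contact set]\label{prop-contact}
Let $N$ be as in Theorem \ref{thm-criterion}, and let $X\subset N$ be compact and nonempty. Then there is an increasing sequence of smooth convex functions $v_j$ on $N$, with limit $u$, such that
\begin{enumerate}[\rm(a)]
\item $u\le0$ on $X$;
\item $\det(\nabla^2v_j|_\sigma)\ge-K(\sigma)$ for every $j$ and every tangent $2$-plane $\sigma$;
\item the contact set $\Lambda^c=\{(x,\xi)\in\Lambda_u: x\in X,\ u(x)=0\}$ is countably $m$-rectifiable, and
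$$\int_{\Lambda^c}|G|\ge1 .$$
\end{enumerate}
\end{pro}

These propositions are proved in Sections \ref{sec-zeros} and \ref{sec-contact}. We first derive the theorems from them.

\begin{proof}[Proof of Theorem \ref{thm-criterion}]
Let $\iota:M\to N$ be the immersion. The normal bundle $\nu M$ is an $m$-manifold immersed in $TN$, on which $|G|$ pulls back to $\gamma|\det A_\xi|\,d\xi\dvol$. Polar coordinates in the fibers give
\begin{equation}\label{eq-tau}
\tau(M)=\int_{\nu M}\gamma(\xi)\,|\det A_\xi|\,d\xi\dvol .
\end{equation}

Apply Proposition \ref{prop-contact} to $X=\iota(M)$. If $(x,\xi)\in\Lambda^c$ and $x=\iota(p)$, then
$$\ip\xi{\log_x\iota(q)}\le u(\iota(q))\le0\qquad\text{for all }q\in M.$$
So the left hand side has a maximum at $q=p$. Its first and second derivatives there show that $\xi\in\nu_pM$ and $A_\xi\ge0$. Thus $\Lambda^c$ is the image of its preimage $\nu^c\subset\nu M$, and $A_\xi\ge0$ on $\nu^c$. Let $\nu^+=\{\xi\in\nu M:A_\xi>0\}$. By the area formula,
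\begin{equation}\label{ineq-chain}
1\le\int_{\Lambda^c}|G|\le\int_{\nu^c}\gamma\det A_\xi\le\int_{\nu^+}\gamma\det A_\xi\le\frac12\tau(M).
\end{equation}
The last step holds because $\nu^+$ and $-\nu^+$ are disjoint and contribute equally to \eqref{eq-tau}. This proves \eqref{ineq-CL}.

Now suppose that $\tau(M)=2$. By \eqref{ineq-chain}, $\nu^c$ has full measure in the nonempty open cone $\nu^+$. Hence there are $(x_i,\xi_i)\in\Lambda^c$ with $|\xi_i|\to0$, and $u(y)\ge\ip{\xi_i}{\log_{x_i}y}$ gives $u\ge0$ on $N$. Since $\{u\le0\}$ is closed and convex, $u$ vanishes on the closed convex hull $C$ of $X$.

By \cite[Theorem 1.6]{CG}, $C$ is the closure of a convex totally geodesic submanifold $C^\circ$, its relative interior. By (b) and the convexity of $v_j$, we have $\Delta_{C^\circ}v_j\ge2\sqrt{-K(\sigma)}$ for every plane $\sigma$ tangent to $C^\circ$. Since $v_j\uparrow0$ on $C^\circ$, the left hand side tends to $0$ as a distribution. So $C^\circ$ is flat.

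Fix $o\in C^\circ$. Then $\log_o$ maps $C$ isometrically onto a convex body $C'$ of $T_oC^\circ$. The restriction of $\exp_o$ to $T_oC^\circ$ has isometric differential and zero second fundamental form in the interior of $C'$, and by continuity on all of $C'$. Therefore $\iota$ and $\log_o\circ\,\iota:M\to T_oC^\circ$ have the same induced metric and second fundamental form. Normal directions orthogonal to the image of $\alpha$ integrate out in \eqref{eq-tau}, so the two immersions have the same total absolute curvature. By the equality case of the Euclidean theorem \cite{CL}, $\dim C'=n+1$ and $M$ is embedded as the boundary of $C'$.

Conversely, if $M$ bounds a flat convex set of dimension $n+1$, the same comparison of the two immersions gives $\tau(M)=2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
An elementary tensor remains elementary when it is extended by zero to a larger space. So by Theorem \ref{thm-criterion} and Proposition \ref{prop-real}, it is enough, also for products, to show that each of (i)--(iv) makes $R$ a sum of elementary tensors.

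In case (iii), $R$ is elementary with $E=I$. For $R=-\sigma\otimes\sigma$ with $\sigma=e_1\wedge e_2$ we have
\begin{equation}\label{eq-simple}
\mathring R(h)=2(h_{11}h_{22}-h_{12}^2),
\end{equation}
so $R$ is elementary with $E=e_1\otimes e_1+e_2\otimes e_2$. This settles (iv). In case (ii), an eigenbasis of $\Ric$ gives $R=\sum_{i<j}R_{ijij}\,(e_i\wedge e_j)\otimes(e_i\wedge e_j)$, so (iv) holds.

It remains to show that (i) implies (iv). Let $\mathcal C$ be the convex cone generated by the tensors $\sigma\otimes\sigma$ with $\sigma$ decomposable and $|\sigma|=1$. It is closed, since the generators form a compact set and have trace $1$. It contains $A\cdot B$ for all $A,B\ge0$, since $(a\otimes a)\cdot(b\otimes b)=(a\wedge b)\otimes(a\wedge b)$.

Let $x$ be a standard Gaussian vector in $\R^m$, and let $R_x=R(x\wedge\cdot\,,x\wedge\cdot)$. We claim that
\begin{equation}\label{eq-average}
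\mathbb E\big(R_x\cdot(x\otimes x)\big)=6R+\Ric\cdot I .
\end{equation}
Both sides are curvature tensors, so it suffices to compare their sectional curvatures on $e_1\wedge e_2$ for an arbitrary orthonormal basis. With $z=x_2e_1-x_1e_2$, the left hand side gives
\begin{align*}
\mathbb E\,R(x\wedge z,x\wedge z)&=\mathbb E(x_1^2+x_2^2)^2\,R_{1212}+\sum_{a\ge3}(R_{a1a1}+R_{a2a2})\\
&=6R_{1212}+\Ric_{11}+\Ric_{22},
\end{align*}
as claimed. Since $K\le\delta$, the form $S_x=\delta(|x|^2I-x\otimes x)-R_x$ is nonnegative. Using $(x\otimes x)\cdot(x\otimes x)=0$ and $\mathbb E(|x|^2x\otimes x)=(m+2)I$, we rewrite \eqref{eq-average} as
$$
-6R=\mathbb E\big(S_x\cdot(x\otimes x)\big)+\big(\Ric-(m+2)\delta I\big)\cdot I .
$$
Under (i), both terms on the right belong to $\mathcal C$.
\end{proof}

\section{Zeros of the Gauss-Bonnet polynomial}\label{sec-zeros}

In this section we prove Proposition \ref{prop-real} and describe the region where $P_R$ is elliptic.

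A real homogeneous polynomial $p$ is \emph{hyperbolic} with respect to a vector $e$ if $p(e)>0$ and $s\mapsto p(y+se)$ has only real zeros for every real $y$. It is \emph{strictly} hyperbolic if these zeros are simple whenever $y\notin\R e$. We use two classical results.

\begin{itemize}
\item (G\aa rding \cite{Garding}) The set $\mathcal K(p)=\{y: p(y+se)\ne0\text{ for all }s\ge0\}$ is an open convex cone, and $p$ is hyperbolic with respect to every $e'\in\mathcal K(p)$. In particular $p(y+ie')\neq0$ for real $y$.
\item (Nuij \cite{Nuij}) For a fixed degree and a fixed $e$, the strictly hyperbolic polynomials form an open set, which is dense in the set of hyperbolic ones.
\end{itemize}

We also use Hurwitz's theorem, by which a nonzero limit of polynomials without zeros in a domain has no zeros there.

Let $\dim V=d$, and let $\mathcal H$ be the set of real-rooted real polynomials of degree $d$ on $\Sym(V)$ whose part of top degree is $\det$. It is closed. For a polynomial $P$ of degree $d$, write $\widehat P(A,t)=t^dP(A/t)$. If the top part of $P$ is $\det$, then $P\in\mathcal H$ if and only if $\widehat P$ is hyperbolic with respect to $(I,0)$. By G\aa rding's theorem, $I$ may be replaced here by any $E>0$.

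For a quadratic form $\kappa$ on $\Sym(V)$, let $\kappa(\partial)$ be the second order operator defined by $\kappa(\partial)e^{\ip hA}=\kappa(h)e^{\ip hA}$.

\begin{lem}\label{lem-preserver}
Let $E\ge0$ be nonzero. Suppose that $\kappa(h)\ge0$ for $h\ge0$, and that $\kappa(h)\le0$ for $\ip hE=0$. Then $e^{-\kappa(\partial)}$ maps $\mathcal H$ into itself.
\end{lem}

\begin{proof}
We first reduce to the case $E>0$. By the second hypothesis there is $F\in\Sym(V)$ with $\kappa(h)\le\ip hE\ip hF$ for all $h$. By the first, $\ip hF\ge0$ for $h>0$, so $F\ge0$. Then $\kappa(h)+\eta\ip hI\ip hF$ satisfies both hypotheses with $E+\eta I$ in place of $E$, and we may let $\eta\downarrow0$.

So let $E>0$, $P\in\mathcal H$ and $\varepsilon>0$. Choose $Q$ close to $P$ such that $\widehat Q$ is strictly hyperbolic with respect to $(E,0)$, and let $\mathcal K\subset\Sym(V)$ be the cone of its top part $\widehat Q(\cdot,0)$. Given $\eta>0$, if $Q$ is close enough to $P$, then $\mathcal K$ contains $a\otimes a+\eta E$ for all unit vectors $a$. Any $h$ with $\ip hE=1$ and $\ip h\cdot>0$ on $\mathcal K$ then satisfies $h\ge-\eta I$. Taking $\eta$ small, we obtain by compactness that
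\begin{equation}\label{ineq-kappa}
\kappa(h)+\varepsilon\ip hE^2>0\qquad\text{whenever }\ip h\cdot>0\text{ on }\mathcal K .
\end{equation}

Put $\mathcal D=\kappa(\partial)+\varepsilon\partial_E^2$ and $Q_t=e^{-t\mathcal D}Q$. All the $Q_t$ have the same top part. We claim that $\widehat Q_t$ is strictly hyperbolic for all $t\ge0$. The lemma follows by taking $t=1$ and letting first $Q\to P$ and then $\varepsilon\to0$.

Suppose that $t_0>0$ is the first time at which the claim fails. Then $\widehat Q_{t_0}$ is hyperbolic, but not strictly so. Since the top part has not changed, there is $A_0$ such that $s\mapsto Q_{t_0}(A_0+sE)$ has a zero of order $r\ge2$ at $s=0$. Let $q_t=\pm\partial_E^{r-2}Q_t$ and $q=q_{t_0}$, with the sign chosen so that
$$
q(A_0)=\partial_Eq(A_0)=0,\qquad c:=\partial_E^2q(A_0)>0 .
$$
By Rolle's theorem, $s\mapsto q_t(A+sE)$ has only real zeros for all $A$ and $0\le t\le t_0$. We take four limits as $\eta\downarrow0$, and apply Hurwitz's theorem to each.

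First, for $B\in\Sym(V)$,
$$\eta^{-2}q(A_0+\eta^2B+\eta sE)\to\partial_Bq(A_0)+\tfrac c2s^2 .$$
Hence $\partial_Bq(A_0)\le0$ for all $B$, that is, $dq(A_0)=0$.

Second, if $T$ is the Hessian of $q$ at $A_0$, then
$$2\eta^{-2}q(A_0+\eta(B+sE))\to T(B+sE,B+sE).$$
Hence $T(B,E)^2\ge c\,T(B,B)$ for all $B$, with equality for $B=E$. So we can write
$$
T=h_0\otimes h_0-\sum_{i\ge1}h_i\otimes h_i,\qquad \ip{h_0}{\cdot}=c^{-1/2}\,T(E,\cdot),\qquad\ip{h_i}E=0\quad(i\ge1).
$$

Third, $Q_{t_0}$ has no zero in the tube $\Sym(V)+i\mathcal K$, by G\aa rding's theorem. For $Z$ in the tube, the zeros of $s\mapsto Q_{t_0}(Z+sE)$ therefore lie in the open lower half-plane. By the Gauss-Lucas theorem, so do the zeros of its nonzero derivatives. Thus $\partial_Eq$ has no zero in the tube, and neither has
$$T(E,Z)=\lim\eta^{-1}\partial_Eq(A_0+\eta Z).$$
Since $\mathcal K$ is connected and contains $E$, we get $\ip{h_0}\cdot>0$ on $\mathcal K$. By \eqref{ineq-kappa} and the second hypothesis,
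$$
\mathcal Dq(A_0)=\kappa(h_0)+\varepsilon\ip{h_0}E^2-\sum_{i\ge1}\kappa(h_i)>0 .
$$

Finally, $\partial_tq_t=-\mathcal Dq_t$ gives
$$\eta^{-2}q_{t_0-\eta^2}(A_0+\eta sE)\to\mathcal Dq(A_0)+\tfrac c2s^2 .$$
This limit has non-real zeros, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-real}]
In the algebra used in \eqref{eq-P-exp} we have $\partial_Be^A=B\cdot e^A$. We claim that
$$\tfrac13\mathring R(\partial)\,e^A=-R\cdot e^A .$$
The tensors $\sigma\otimes\sigma$ with $\sigma$ decomposable span the space of curvature tensors. So by linearity we may take $R=-\sigma\otimes\sigma$ with $\sigma=e_1\wedge e_2$. Let $B_{ij}=\frac12(e_i\otimes e_j+e_j\otimes e_i)$. By \eqref{eq-simple}, $\mathring R(\partial)$ multiplies $e^A$ by
$$2(B_{11}\cdot B_{22}-B_{12}\cdot B_{12})=2\big(1+\tfrac12\big)\sigma\otimes\sigma=-3R,$$
as claimed. It follows from \eqref{eq-P-exp} that
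$$P_R=e^{-\frac13\mathring R(\partial)}\det .$$

If $h\ge0$ is diagonal with entries $h_i$, then $\mathring R(h)=-\sum_{i\ne j}R_{ijij}h_ih_j$, which is nonnegative when $K\le0$. So $\kappa=\frac13\mathring R$ satisfies the hypotheses of Lemma \ref{lem-preserver} when $R$ is elementary. Since $\det\in\mathcal H$, it remains to apply the lemma once for each summand.
\end{proof}

For a subspace $W\subset V$, let $P_W$ be the Gauss-Bonnet polynomial of $R|_W$, with $P_W=\det=1$ if $W=0$. Put
$$
\Gamma_W=\{A\in\Sym(W):\ P_W(A+sI)>0\text{ for all }s\ge0\}.
$$
Since $P_W(A+sI)$ is monic in $s$, this is an open condition on $(R,A)$. If $P_W$ is real-rooted, it means that all coefficients of $s\mapsto P_W(A+sI)$ are positive. Let $\Pi\in\Sym(V)$ be the orthogonal projection onto $W^\perp$, and extend forms on $W$ by zero.

\begin{lem}\label{lem-Gamma}
Suppose that $P_R=P_V$ is real-rooted. Then so is every $P_W$, and the following hold.
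\begin{enumerate}[\rm(a)]
\item $\Gamma_W$ is convex, and $A+B\in\Gamma_W$ whenever $A\in\Gamma_W$ and $B\ge0$.
\item If $A\in\Gamma_W$, then $A>0$ and $P_W(A)\le\det A$.
\item If $A\in\Gamma_V$, then $P_W(A|_W)\ge0$.
\item If $A\in\Gamma_W$, then $A+\lambda\Pi\in\Gamma_V$ for all large $\lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $k=\dim W^\perp$. By \eqref{eq-P-exp},
\begin{equation}\label{eq-restrict}
P_W(A|_W)=\lim_{\lambda\to\infty}\lambda^{-k}P_V(A+\lambda\Pi).
\end{equation}
So $P_W$ is real-rooted by Hurwitz's theorem.

The slices of the open convex cone $\mathcal K(\widehat P_W)$ at $t=1$ and $t=0$ are $\Gamma_W$ and the positive definite cone. This gives (a), and (c) follows from (a) and \eqref{eq-restrict}.

For (b), note that $\widehat P_W(A,t)$ is even in $t$. So the cone contains $(A,-1)$ along with $(A,1)$. Hence it contains $(A,0)$, and $A>0$. By G\aa rding's theorem the zeros $\mu_i$ of $\mu\mapsto P_W(\mu A)$ are real. They are symmetric about $0$, and less than $1$ by (a). Therefore
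$$P_W(A)=\det A\prod_{\mu_i>0}(1-\mu_i^2)\le\det A .$$

For (d), \eqref{eq-P-exp} gives $P_V(A+\lambda\Pi+sI)=\sum_{j=0}^k(\lambda+s)^jc_j(s)$, where the polynomials $c_j$ do not depend on $\lambda$ and have degree at most $\dim W$. The last one, $c_k(s)=P_W(A+sI)$, is at least a positive multiple of $(1+s)^{\dim W}$ for $s\ge0$. So for large $\lambda$ the sum is positive for all $s\ge0$.
\end{proof}

\section{Lower bound on the contact set}\label{sec-contact}

This section contains the proof of Proposition \ref{prop-contact}.

\subsection*{The Mathai-Quillen form}
Let $\Omega_{ij}=\sum_{k<l}R_{ijkl}\,\theta^k\wedge\theta^l$. Consider the forms on $TN$ with values in $\Lambda TN$, multiplied as in Section 2, and let $[\,\cdot\,]$ now denote the coefficient of $e_1\wedge\dots\wedge e_m$. Put
$$
S=-\tfrac12|\xi|^2+\sum_iD\xi^i\otimes e_i+\sum_{i<j}\Omega_{ij}\otimes e_i\wedge e_j,\qquad U=(2\pi)^{-m/2}[e^S].
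$$
The $m$-form $U$ is closed \cite{MQ}. We recall the reason, in order to fix the signs. Let $D$ be the covariant exterior derivative, and $i_\xi$ the contraction with $\xi$ in the second factor. The second Bianchi identity gives
$$DS=-\sum_i\xi^iD\xi^i+\sum_{i,j}\xi^j\,\Omega_{ij}\otimes e_i=-i_\xi S .$$
Hence $d[e^S]=[DS\cdot e^S]=-[i_\xi e^S]=0$.

Let $U_s$ be the form obtained from $U$ on replacing each $D\xi^i$ by $D\xi^i+s\theta^i$. It is a polynomial in $s$.

The forms $(\theta^i,D\xi^i)$ identify $T_{(x,\xi)}TN$ with $T_xN\oplus T_xN$. For a subspace $W\subset T_xN$ and $A\ge0$ in $\Sym(W)$, consider the $m$-plane
$$
L(W,A)=\{(w,Aw+w'):\ w\in W,\ w'\in W^\perp\}.
$$
Choose the frame at $x$ so that $e_1,\dots,e_d$ span $W$. We orient $L(W,A)$ by the basis $\mathbf b$ consisting of $(e_i,Ae_i)$ for $i\le d$ and $(0,e_i)$ for $i>d$. On the last $m-d$ vectors only the forms $D\xi^i$ with $i>d$ are nonzero, and so
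\begin{equation}\label{eq-U-plane}
U_s(\mathbf b)=\gamma(\xi)\,P_W(A+sI),\qquad G(\mathbf b)=\gamma(\xi)\det A .
\end{equation}

The differential of $\Exp(x,\xi)=\exp_x\xi$ is an orientation preserving isomorphism on each $L(W,A)$. Indeed, it sends $(a,b)$ to $Y(1)$, where $Y$ is the Jacobi field along $t\mapsto\exp_x t\xi$ with $Y(0)=a$ and $Y'(0)=b$. The function $|Y|^2$ is convex and $\ip ab\ge0$, so $Y(1)=0$ forces $Y=0$. This holds for all $\xi$, and for $\xi=0$ the map is $(a,b)\mapsto a+b$, which preserves orientation.

\subsection*{The envelope}
Write $\Gamma_x=\Gamma_{T_xN}$, and define
$$
\mathcal A=\{v\in C^\infty(N):\ \nabla^2v(x)\in\Gamma_x\text{ for all }x,\ \ v<0\text{ on }X\},\qquad u=\sup_{v\in\mathcal A}v .
$$
Let $B$ be a closed ball containing $X$, with center $o$ and radius $\rho$, and let $r=d(o,\cdot)$. Recall that $\nabla^2r^2\ge2I$. So $\mathcal A$ contains $f(r^2)$ for a convex $f$ with $f'$ large enough and $f(\rho^2)<0$. By Lemma \ref{lem-Gamma}(b), the members of $\mathcal A$ are convex. Hence $u$ is convex and lower semicontinuous, and $u\le0$ on $X$. Adding a positive multiple of $r^2-\rho^2$ preserves $\mathcal A$, so $u=+\infty$ outside $B$.

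For $\eta>0$ let $\max_\eta(a,b)=\frac12(a+b+\chi(a-b))$, where $\chi$ is smooth and convex with $\chi(t)=|t|$ for $|t|\ge\eta$. Then $\max\le\max_\eta\le\max+\eta$. The Hessian of $\max_\eta(v,v')$ is a convex combination of $\nabla^2v$ and $\nabla^2v'$ plus a nonnegative form. By Lemma \ref{lem-Gamma}(a), it lies in $\Gamma_x$ whenever these two do. Thus any two members of $\mathcal A$ lie below a third. By Lindel\"of's theorem there is an increasing sequence $v_j\in\mathcal A$ with $v_j\uparrow u$.

We next parametrize $\Lambda=\Lambda_u$. By convexity along geodesics,
\begin{equation}\label{eq-touch}
(x,\nabla\phi(x))\in\Lambda\quad\text{if $\phi$ is smooth and $u-\phi$ has a finite minimum at }x .
\end{equation}
For $t>0$ let $J_t(z)$ be the unique minimum point of $u+\frac1{2t}d^2(\cdot,z)$. The map $J_t:N\to B$ is $1$-Lipschitz \cite[Theorem 2.2.22]{Bacak}. By \eqref{eq-touch} and the convexity of $d^2(\cdot,z)$, we have $x=J_t(z)$ if and only if $(x,t^{-1}\log_xz)\in\Lambda$. Hence
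$$\Theta_t(z)=\big(J_t(z),\ t^{-1}\log_{J_t(z)}z\big)$$
is a locally Lipschitz bijection from $N$ onto $\Lambda$. The inverse of $\Theta=\Theta_1$ is the restriction of $\Exp$. We orient $\Lambda$ by $\Theta$.

\begin{lem}\label{lem-mass}
The form $U$ is integrable on $\Lambda$, and $\int_\Lambda U=1$.
\end{lem}

\begin{proof}
The frame identifies $TN$ with $N\times\R^m$, which we give the product metric. For $a\ge1$, the set $\Lambda\cap\{|\xi|\le a\}$ lies in the image of the ball $\{r\le\rho+1\}$ under $\Theta_{1/a}$, and this map has Lipschitz constant $O(a)$ there. So that set has area $O(a^m)$.

Contract $N$ to $o$ along geodesics, keeping the $\R^m$ component fixed. Since $U$ is closed, the homotopy formula gives
$$U=\gamma(\xi)\,d\xi^1\wedge\dots\wedge d\xi^m+d\beta .$$
Over $B$, the coefficients of $U$ and $\beta$ are bounded by $\gamma$ times a polynomial in $|\xi|$. By the area bound, all these forms are integrable on $\Lambda$, and Stokes' theorem with a cutoff in $|\xi|$ gives $\int_\Lambda d\beta=0$.

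The integral of the first term is the degree of the proper map $z\mapsto\log_{J_1(z)}z\in\R^m$. Moving $J_1(z)$ to $o$ inside $B$ gives a proper homotopy from this map to $\log_o$. So the degree is $1$.
\end{proof}

\begin{lem}\label{lem-planes}
For almost every $z$, the map $\Theta$ is differentiable at $z$, and $d\Theta_z$ is an orientation preserving isomorphism onto a plane $L(W,A)$. Moreover, either $P_W(A)=0$ or $A\in\Gamma_W$.
\end{lem}

\begin{proof}
Let $J^j$ and $\Theta^j$ be defined like $J_1$ and $\Theta$, with $v_j$ in place of $u$. Fix $z$. The points $J^j(z)$ stay bounded, because $v_1\le v_j\le u$. Any limit point $x$ satisfies
$$v_i(x)+\tfrac12d^2(x,z)\le\min\big(u+\tfrac12d^2(\cdot,z)\big)\qquad\text{for every }i,$$
so $x=J_1(z)$. Since the $J^j$ are $1$-Lipschitz, $\Theta^j\to\Theta$ locally uniformly, with locally uniform Lipschitz bounds. By the weak continuity of minors \cite[Theorem 8.20]{Dacorogna}, $(\Theta^j)^*\omega\to\Theta^*\omega$ weakly for every smooth form $\omega$ on $TN$.

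The map $\Theta^j$ parametrizes the graph of $\nabla v_j$, whose tangent planes are $L(T_xN,\nabla^2v_j)$. So it pulls $\sum\theta^i\wedge D\xi^i$ back to zero, and the same holds for $\Theta$ almost everywhere. As $\Exp\circ\,\Theta$ is the identity, the image $L$ of $d\Theta_z$ has dimension $m$, and is thus Lagrangian. Any two points $(x,\xi)$, $(y,\zeta)$ of $\Lambda$ satisfy $\ip\xi{\log_xy}+\ip\zeta{\log_yx}\le0$, which gives $\ip ab\ge0$ for $(a,b)\in L$. Hence $L=L(W,A)$ with $A\ge0$, where $W$ is the projection of $L$ to the first factor. Both $d\Theta_z$ and $d\Theta^j_z$ preserve orientation, since $d\Exp$ does.

By \eqref{eq-U-plane}, each coefficient of the polynomial $s\mapsto(\Theta^j)^*U_s$ is a positive $m$-form on $N$. Passing to the weak limit, we find that for almost every $z$ all coefficients of $s\mapsto P_W(A+sI)$ are nonnegative. If the constant term is not zero, then $A\in\Gamma_W$.
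\end{proof}

The maximality of $u$ rules out the second alternative away from the contact set.

\begin{lem}[Key lemma]\label{lem-key}
Suppose that $\Theta$ is differentiable at $z$, and that $d\Theta_z$ has image $L(W,A)$ with $A\in\Gamma_W$. Then $\Theta(z)\in\Lambda^c$.
\end{lem}

\begin{proof}
Let $\Theta(z)=(x,\xi)$. Choose $\varepsilon>0$ with $A-\varepsilon I\in\Gamma_W$. By Lemma \ref{lem-Gamma}(d) there is $A'\in\Gamma_x$ with $A'|_W=A-\varepsilon I$. In normal coordinates $y$ at $x$, put
$$\phi(y)=u(x)+\ip\xi y+\tfrac12A'(y,y).$$
Since $(x,\xi)\in\Lambda$, we have $u-\phi\ge-c|y|^2$ on $N$ for some constant $c$. We claim that $u>\phi$ in a punctured neighborhood of $x$.

If not, there are points $y_j\ne0$ with $r_j=|y_j|\to0$ and $u(y_j)\le\phi(y_j)$. Let
$$\psi_j(y)=\frac\varepsilon8|y|^2\Big(2-\frac{|y|^2}{r_j^2}\Big).$$
The function $u-\phi-\psi_j$ is lower semicontinuous and coercive. It vanishes at $0$ and is negative at $y_j$. So it has a minimum point $x_j\ne0$, and $-c|x_j|^2-\psi_j(x_j)<0$ gives $|x_j|=O(r_j)$. By \eqref{eq-touch}, $(x_j,\xi_j)\in\Lambda$, where
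$$
\xi_j=\nabla(\phi+\psi_j)(x_j)=\xi+A'x_j+\lambda_jx_j+O(|x_j|^2),\qquad\lambda_j=\frac\varepsilon2\Big(1-\frac{|x_j|^2}{r_j^2}\Big).
$$
Along a subsequence, $x_j/|x_j|$ tends to a unit vector $w$, and $\lambda_j\to\lambda\le\varepsilon/2$. Since $(x_j,\xi_j)=\Theta(\Exp(x_j,\xi_j))$ and $\Theta$ is differentiable at $z$, the limit $(w,A'w+\lambda w)$ of $(x_j,\xi_j-\xi)/|x_j|$ lies in $L(W,A)$. Thus $w\in W$ and
$$A(w,w)=A'(w,w)+\lambda\le A(w,w)-\varepsilon/2 .$$
This is impossible, and the claim follows.

Now suppose that $(x,\xi)\notin\Lambda^c$, so that $x\notin X$ or $u(x)<0$. Take a small closed ball $B'$ around $x$ such that $\nabla^2\phi(y)\in\Gamma_y$ on $B'$, $u>\phi$ on $\partial B'$, and $\phi<0$ on $B'\cap X$. By compactness there are $j$ and $\eta>0$ with
$$
v_j>\phi+3\eta\ \text{ on }\partial B',\qquad\phi+3\eta<0\ \text{ on }B'\cap X,\qquad v_j+\eta<0\ \text{ on }X .
$$
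The function equal to $\max_\eta(v_j,\phi+\eta)$ on $B'$ and to $v_j$ elsewhere belongs to $\mathcal A$. Its value at $x$ is at least $u(x)+\eta$, which contradicts the definition of $u$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-contact}]
Part (a) holds by construction. Part (b) is Lemma \ref{lem-Gamma}(c) for $W=\sigma$, because $P_\sigma(A)=\det A+K(\sigma)$.

The set $\Lambda^c$ is a Borel subset of $\Lambda=\Theta(N)$, so it is countably $m$-rectifiable. By \eqref{eq-U-plane} and Lemmas \ref{lem-planes} and \ref{lem-key}, $U$ vanishes almost everywhere on $\Lambda\setminus\Lambda^c$. By Lemmas \ref{lem-planes} and \ref{lem-Gamma}(b), $U\le|G|$ almost everywhere on $\Lambda$. Together with Lemma \ref{lem-mass}, this gives
$$1=\int_\Lambda U=\int_{\Lambda^c}U\le\int_{\Lambda^c}|G| ,$$
which is (c).
\end{proof}

We end with two remarks on the range of the method.

\begin{rem}
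Neither of the conditions (iii) and (iv) in Theorem \ref{thm-main} implies the other. By \eqref{eq-simple}, $\mathbb H^2\times\R$ satisfies (iv) but not (iii). Conversely, consider the curvature tensor on $\mathbb C^2$ with $K(a\wedge b)=-|\det_{\mathbb C}(a,b)|^2$ for orthonormal $a,b$. If $h=\sum h_i\,e_i\otimes e_i$, then $\mathring R(h)=2\det_{\mathbb C}(\sum h_ie_ie_i^*)$ by the Cauchy-Binet formula, so (iii) holds. But (iv) fails, because $K$ vanishes on all complex lines and no nonzero decomposable real $2$-form does.
\end{rem}

\begin{rem}\label{rem-limit}
Let $\omega=e_1\wedge e_2+e_3\wedge e_4$, and let $R$ be the curvature tensor on $\R^4$ with $K(a\wedge b)=-\omega(a,b)^2$. Up to symmetries, its nonzero components are
$$R_{1212}=R_{3434}=-1,\qquad R_{1234}=-\tfrac23,\qquad R_{1342}=R_{1423}=\tfrac13 .$$
Then $P_R(sI)=s^4-2s^2+\frac53$ has no real zero. So Theorem \ref{thm-criterion} needs more than $K\le0$.
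\end{rem}

The pinching constant in Theorem \ref{thm-main} tends to $1$ as $m\to\infty$. We have not been able to decide whether this is necessary.

\begin{prob}
Is there a constant $\lambda<1$, independent of the dimension, such that \eqref{ineq-CL} holds in every Cartan-Hadamard manifold with $-1\le K\le-\lambda$?
\end{prob}

\end{document}
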